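\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EC}{\mathcal{E}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}
\title[A short proof of the Wolff circular maximal theorem]{A Short Proof of the Variable Coefficient Wolff Circular Maximal Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an elementary, self-contained proof of the $L^3$ estimate for the Wolff circular maximal function and of Zahl's extension of it to curves with cinematic curvature. The proof also improves the loss from $\delta^{-\epsilon}$ to $\log^3(1/\delta)$. A pointwise inequality reduces the estimate to a bound for the number of edges in a labelled graph, and this bound follows from a signed count of closed walks of length four.
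\end{abstract}
\maketitle

\section{Introduction}
The circular maximal function of Wolff \cite{Wolff1} is
\[
M^\delta f(r)=\sup_{x\in\RR^2}\frac{1}{|C^\delta(x,r)|}\int_{C^\delta(x,r)}|f|,
\qquad C^\delta(x,r)=\big\{y\colon \big||x-y|-r\big|<\delta\big\}.
\]
Wolff showed that its norm from $L^3(\RR^2)$ to $L^3([1/2,1])$ is $O_\epsilon(\delta^{-\epsilon})$ for every $\epsilon>0$. No smaller exponent can replace $3$. It follows that a Besicovitch--Rado--Kinney (BRK) set, meaning a compact planar set containing circles of all radii in $[1/2,1]$, has Hausdorff dimension $2$.

Kolasa and Wolff \cite{KW} studied a variable coefficient version. Let $\Phi$ be a real function defined near $(a,b)\in\RR^2\times\RR^2$. The \emph{cinematic curvature} conditions, which originate with Sogge \cite{Sogge}, are
\begin{equation}\label{cinematic}
\nabla_y\Phi(a,b)\neq0,\qquad
\det\nabla_x\begin{bmatrix}e\cdot\nabla_y\Phi\\[2pt]
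e\cdot\nabla_y\big(\frac{e\cdot\nabla_y\Phi}{|\nabla_y\Phi|}\big)\end{bmatrix}(a,b)\neq0,
\end{equation}
where $|e|=1$ and $e\perp\nabla_y\Phi(a,b)$. Fix sufficiently small open neighborhoods $U_1$ of $a$ and $U_2$ of $b$. Put $\Gamma(x,r)=\{y\in U_2\colon\Phi(x,y)=r\}$, write $\Gamma^\delta(x,r)$ for its $\delta$--neighborhood, and define
\[
M_\Phi^\delta f(r)=\sup_{x\in U_1}\frac1\delta\int_{\Gamma^\delta(x,r)}|f|.
\]
A \emph{cinematic BRK set} is a compact set that contains a nonempty curve $\Gamma(x_r,r)$, $x_r\in U_1$, for every $r$ in a set of positive measure.

Zahl proved the $L^3$ bound for $M_\Phi^\delta$ with loss $\delta^{-\epsilon}$, first for algebraic $\Phi$ \cite{Zahl1} and then for smooth $\Phi$ \cite[Theorem 1]{Zahl2}. The latter proof counts tangency rectangles by polynomial partitioning, using lemmas modelled on \cite{Wolff2}, and then applies an induction on scales due to Schlag \cite{Schlag}. Pramanik, Yang and Zahl \cite{PYZ} found a proof that works for $\Phi\in C^3$. They perturb the curves so that tangency rectangles become lenses, invoke the lens bound of Marcus and Tardos \cite{MT}, and pass from the resulting bilinear estimate to a linear one. A further proof, which covers tangencies of higher order and uses real algebraic geometry, is in \cite{Zahl3}.

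\subsection{New results}
We give a short proof of Zahl's theorem in the following stronger form.

\begin{thm}\label{main}
Let $\Phi$ be a $C^3$ function satisfying \eqref{cinematic}. There is a constant $C$ such that for all $0<\delta<1/2$,
\[
\norm{M_\Phi^\delta f}_{L^3(\RR)}\leq C\log^3(1/\delta)\norm{f}_{L^3(\RR^2)}.
\]
Consequently, cinematic BRK sets have Hausdorff dimension $2$.
\end{thm}

\begin{cor}\label{circles}
For $0<\delta<1/2$ we have $\norm{M^\delta f}_{L^3([1/2,1])}\lesssim\log^3(1/\delta)\norm{f}_{L^3(\RR^2)}$, and the $\delta$--neighborhood of a BRK set has area $\gtrsim\log^{-9}(1/\delta)$.
\end{cor}

The logarithmic bounds appear to be new even for circles: Chen and Yang \cite{CY} report no lower bound for this area better than $c_\epsilon\delta^\epsilon$. We do not claim that our powers of the logarithm are optimal.

\begin{rem}
We normalize by $\delta$, as in \cite{Zahl3}. In \cite{Zahl2} one divides by $|\Gamma^\delta(x,r)|$, and $f$ is taken to be supported near $b$ (see \S2.1 there). If $f$ is supported in a fixed compact subset of $U_2$ and $\delta$ is small, then every curve that contributes has length $\sim1$, so the two operators are comparable. Some such convention is necessary, because $\Gamma(x,r)$ can be an arbitrarily short arc at the boundary of $U_2$.
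\end{rem}

\subsection{Proof sketch}
By duality, we must bound $\int N^{3/2}$, where $N$ counts the thickened curves through a point. Since $N^2$ counts pairs, we assign each pair of curves to one of its two members and group the pairs into \emph{stars}. However this is done, $N^{3/2}$ is controlled by a sum of square roots, one for each star, and each of these can be integrated by Cauchy--Schwarz. We label each nearly tangent pair by the approximate position of its tangency, and we repeatedly remove the largest star whose pairs have a common label.

It remains to show that large stars exist as long as many pairs are left. The pairs form a labelled graph. Two curves cross at most twice, and this forces the labels around a four-cycle to be in cyclic order, unless two adjacent labels are equal. A sum of squares then shows that four-cycles with equal adjacent labels must be plentiful, which gives a large star.

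The argument needs no tangency rectangles, partitioning, random sampling, perturbation of curves, two-ends reduction or induction on scales, and it quotes no incidence theorem.

\subsection{Credits}
The closest earlier work is \cite{PYZ}. From it we take the formulation in terms of $C^2$ graphs, the use of lenses, and the use of C\'ordoba's $L^2$ argument \cite{Cordoba} near each tangency. The graph of lenses goes back to Tamaki and Tokuyama \cite{TT}, and its four-cycles were exploited in \cite{ANPPSS}. A lens count sensitive to local degrees appears in \cite{CZ}.

The signed sum of squares in \S\ref{countSec} is an idea of Pinchasi and Radoi\v{c}i\'c \cite{PR}, and Marcus and Tardos \cite{MT} applied it on dyadic blocks. For distinct labels, the corresponding $n^{3/2}\log n$ bound for edge-ordered graphs is known \cite{GMNPTV}, even without the logarithm \cite{JJMT}. The harmonic sum in \S\ref{starSec} is the usual analysis of greedy covering \cite{Chvatal}. The arguments of \S\ref{initialSec} and the appendix are standard.

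Our contributions are the reduction to stars and a short form of the four-cycle count that allows repeated labels.

\section{Proof of Theorem \ref{main}}
\subsection{Initial reductions}\label{initialSec}
After a rigid motion in $y=(s,u)$, we may assume that $b=0$, $e=(1,0)$ and $\Phi_s(a,0)=0<\Phi_u(a,0)$. Write $z=(x,r)$. Cinematic curvature is used only through the next lemma.

\begin{lem}\label{graphs}
If $U_1,U_2$ are small enough, there are $c>0$, a compact interval $I$ with $|I|\le1$, and functions $\gamma_z\in C^2(I)$, for $z\in U_1\times\Phi(U_1\times U_2)$, such that:
\begin{enumerate}
\item[(i)] $\Gamma^\delta(z)\subset\{(s,u)\colon s\in I,\ |u-\gamma_z(s)|<2\delta\}$ whenever $\delta<|I|/4$;
\item[(ii)] for all $z,z'$ there is $k\in\{0,1,2\}$ with $|\gamma_z^{(k)}-\gamma_{z'}^{(k)}|\geq c|z-z'|$ on all of $I$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $z_0=(a,\Phi(a,0))$. The implicit function theorem gives a ball $Z$ about $z_0$ and intervals $I,J$ centered at $0$ such that, for $z\in Z$, the solutions of $\Phi(x,s,u)=r$ in $I\times J$ form a graph $u=\gamma_z(s)$, $s\in I$. The map $F(z,s)=(\gamma_z,\gamma_z',\gamma_z'')(s)$ is $C^1$. With $p=-\Phi_s/\Phi_u$, we have $\gamma_z'=p$ and $\gamma_z''=p_s+pp_u$ along the graph.

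The two entries of the column in \eqref{cinematic} are $-p\,\Phi_u$ and $-p_s(1+p^2)^{-3/2}$. Since $p(a,0)=0$, the determinant condition says that $\nabla_xp$ and $\nabla_xp_s$ are independent at $(a,0)$. Hence so are $\nabla_xp$ and $\nabla_x(p_s+pp_u)$. Use $(x,u)$ as coordinates near $z_0$, where $r=\Phi(x,0,u)$. In these coordinates $F(\cdot,0)=(u,p,p_s+pp_u)$, so $B=D_zF(z_0,0)$ is invertible.

Choose $c>0$ with $|B\xi|_\infty\geq2c|\xi|$ for all $\xi$. Shrink $Z$ and $I$ so that $|I|\le1$, and so that $|\gamma_z'|\leq1$ and $\norm{D_zF-B}\leq c$ on $Z\times I$. Then
\[
|F(z,s)-F(z',s)-B(z-z')|\leq c|z-z'|\qquad(z,z'\in Z,\ s\in I),
\]
and a coordinate of $B(z-z')$ of largest modulus gives (ii). Finally, take $U_1,U_2$ so small that $U_2\subset\frac12I\times J$ and $U_1\times\Phi(U_1\times U_2)\subset Z$. Then (i) follows from $|\gamma_z'|\le1$.
\end{proof}

After a vertical dilation, the theorem reduces to the following statement, in which $\delta$ no longer appears. Throughout, $L=\log(2n)$.

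\begin{lem}\label{strips}
Let $I$ be a compact interval with $|I|\leq1$, and let $g_1,\ldots,g_n\in C^2(I)$. Suppose that for all $i\neq j$ there is $k\in\{0,1,2\}$ with
\begin{equation}\label{sep}
|g_i^{(k)}-g_j^{(k)}|\geq|i-j|\quad\text{on all of }I.
\end{equation}
Let $T_i=\{(s,u)\colon s\in I,\ |u-g_i(s)|<1/2\}$ and $N=\sum_i\chi_{T_i}$. Then $\int N^{3/2}\lesssim nL^4$, with an absolute implied constant.
\end{lem}

\begin{proof}[Proof of Theorem \ref{main}, assuming Lemma \ref{strips}]
For $\delta\geq|I|/4$, H\"older's inequality suffices. Otherwise, cut the $r$--axis into intervals of length $4\delta/c$. We treat the even-numbered intervals; the odd ones are handled in the same way. Discard those on which $M_\Phi^\delta f$ vanishes identically, which leaves $O(1/\delta)$ intervals. For each of these choose $z=(x,r)$, with $r$ in the interval, so that $\delta^{-1}\int_{\Gamma^\delta(z)}|f|$ is at least half the supremum of $M_\Phi^\delta f$ there. Arrange these normalized integrals as $A_1\geq A_2\geq\cdots$.

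Fix $n$, and list the parameters that give $A_1,\ldots,A_n$ as $z_1,\ldots,z_n$, in increasing order of $r$. Then $|z_i-z_j|\geq4\delta|i-j|/c$. By Lemma \ref{graphs}, the functions $g_i=\gamma_{z_i}/(4\delta)$ satisfy \eqref{sep}, and the map $(s,u)\mapsto(s,u/(4\delta))$ sends $\Gamma^\delta(z_i)$ into $T_i$. By H\"older's inequality and Lemma \ref{strips},
\[
nA_n\leq\frac1\delta\int|f|\sum_{i=1}^n\chi_{\Gamma^\delta(z_i)}\lesssim\frac1\delta\big(\delta n\log^4(1/\delta)\big)^{2/3}\norm f_3.
\]
Thus $\delta A_n^3\lesssim n^{-1}\log^8(1/\delta)\norm f_3^3$. Summing over $n\lesssim1/\delta$ gives
\[
\norm{M_\Phi^\delta f}_3^3\lesssim\log^9(1/\delta)\norm f_3^3.
\]
The statement about dimension is deduced in Appendix \ref{app}.
\end{proof}

\subsection{Reduction to a counting lemma}\label{starSec}
For $i\neq j$, let
\[
E_{ij}=\{s\in I\colon|g_i(s)-g_j(s)|<1\}.
\]
A \emph{star} is a set $S$ of pairs $\{i,j\}$ that all contain a given index, called its center. Define
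\[
\cost(S)=\int_I\Big(\sum_{\{i,j\}\in S}\chi_{E_{ij}}\Big)^{1/2}.
\]
If these sets $E_{ij}$ all lie in one interval of length $\rho$, then Cauchy--Schwarz gives
\begin{equation}\label{CS}
\cost(S)\leq\Big(\rho\sum_{\{i,j\}\in S}|E_{ij}|\Big)^{1/2}.
\end{equation}

\begin{lem}\label{stars}
If every pair belongs to some star of a family $\mathcal S$, then
\[
\int N^{3/2}\leq n+2\sum_{S\in\mathcal S}\cost(S).
\]
\end{lem}

\begin{proof}
Let $d_S=\sum_{\{i,j\}\in S}\chi_{T_i\cap T_j}$. Then $N^2\leq N+2\sum_Sd_S$. Since $S$ is a star, $d_S\leq N$. Dividing by $N^{1/2}$ where $N\geq1$, we obtain
\[
N^{3/2}\leq N+2\sum_Sd_S^{1/2}.
\]
If $S$ has center $i$, then $d_S(s,u)\leq\chi_{T_i}(s,u)\sum_{\{i,j\}\in S}\chi_{E_{ij}}(s)$. Now integrate, noting that the vertical sections of $T_i$ have length $1$.
\end{proof}

The next lemma will supply a family of stars of small total cost.

\begin{lem}\label{count}
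Let $g_1,\ldots,g_n$ satisfy \eqref{sep}, let $X\subset I$ have at most $n$ points, and let $t,\mu$ be positive integers. Let $\EC$ be a set of ordered pairs $(i,j)$ with $0<|i-j|<2t$. Suppose that:
\begin{enumerate}
\item[(i)] for each $(i,j)\in\EC$, the inequality $g_j-g_i<1$ holds at exactly one point of $X$, called the \emph{label} of $(i,j)$;
\item[(ii)] no index belongs to more than $\mu$ pairs of $\EC$ with the same label.
\end{enumerate}
Then $\#\EC\lesssim nL(t\mu)^{1/2}$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{strips}, assuming Lemma \ref{count}]
Call $\{i,j\}$ \emph{transverse} if $|E_{ij}|\leq2/|i-j|$. This is the case whenever \eqref{sep} holds with $k=0$ or $k=1$. The transverse pairs containing a given index form a star, whose cost is $O(L^{1/2})$ by \eqref{CS} with $\rho=1$. So we can cover the transverse pairs at total cost $O(nL^{1/2})$.

Every other pair can be ordered as $(i,j)$ so that $h=g_j-g_i$ satisfies $h''\geq|i-j|$. Its \emph{lens} $\Lambda=\{s\in I\colon h(s)<1\}$ is an interval containing $E_{ij}$, so $2/n<|\Lambda|\leq1$. Define $t,\ell\in2^{\ZZ}$ by
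\[
t\leq|i-j|<2t,\qquad\ell<|\Lambda|\leq2\ell.
\]
Let $\alpha<\beta$ be the endpoints of $\Lambda$. The function $h(s)+\frac t2(s-\alpha)(\beta-s)$ is convex and is at most $1$ at $\alpha$ and $\beta$. As $h>-1$ on $E_{ij}$, it follows that $(s-\alpha)(\beta-s)<4/t$ there. One of these two factors exceeds $\ell/2$, so the other is less than $8/(t\ell)$. Hence
\begin{equation}\label{size}
|E_{ij}|\leq\frac{16}{t\ell}.
\end{equation}

The lens meets $\ell\ZZ$ and is shorter than $3\ell$. We can therefore choose $\kappa\in\{0,1,2\}$ so that it contains exactly one point of $X=I\cap\ell(3\ZZ+\kappa)$. This point is the label of the pair. Since $\ell>1/n$, we have $\#X\leq n$. The triples $(t,\ell,\kappa)$ divide the non-transverse pairs into $O(L^2)$ classes. By Lemma \ref{stars}, it is enough to cover each class at cost $O(nL^2)$.

Fix a class. Remove from it a largest star whose pairs all have the same label, and repeat until nothing is left. Let $S_q$ be the $q$th star removed, let $\mu_q=\#S_q$, and let $m_q$ be the number of pairs present just before its removal. By the choice of $S_q$, Lemma \ref{count} applies to these pairs with $\mu=\mu_q$. Thus $m_q\lesssim nL(t\mu_q)^{1/2}$.

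The lenses of the pairs in $S_q$ share a point, so they lie in an interval of length $4\ell$. By \eqref{CS} and \eqref{size},
\[
\cost(S_q)\leq\Big(4\ell\cdot\mu_q\cdot\frac{16}{t\ell}\Big)^{1/2}=\frac{8\mu_q}{(t\mu_q)^{1/2}}\lesssim nL\,\frac{\mu_q}{m_q}.
\]
Since $\mu_q=m_q-m_{q+1}$, we have $\sum_q\mu_q/m_q\leq\sum_{m=1}^{n^2}1/m\lesssim L$. The class is therefore covered at cost $O(nL^2)$.
\end{proof}

\subsection{Properties of four-cycles}
It remains to prove Lemma \ref{count}. Form a bipartite graph with one white and one black vertex for each index. For each $(i,j)\in\EC$, join white $i$ to black $j$. Write $g_v$ for the function belonging to a vertex $v$, and $s(vw)$ for the label of an edge $vw$.

A \emph{closed walk} will mean a sequence $(v_1,v_2,v_3,v_4)$ of vertices, not necessarily distinct, in which each $v_iv_{i+1}$ is an edge. Subscripts are taken modulo $4$. The labels of the walk are $s_i=s(v_iv_{i+1})$. It is \emph{degenerate} if $s_i=s_{i+1}$ for some $i$. In particular, every closed walk that repeats a vertex is degenerate.

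\begin{lem}\label{cyclic}
After a cyclic shift and possibly a reversal, the labels of a nondegenerate closed walk satisfy $s_1<s_2<s_3<s_4$.
\end{lem}

\begin{proof}
Let $vw$ and $v'w$ be edges with different labels. At the point $s(vw)$, hypothesis (i) of Lemma \ref{count} gives
\begin{align*}
g_w-g_v&<1\leq g_w-g_{v'}\quad\text{if $v$ is white},\\
g_v-g_w&<1\leq g_{v'}-g_w\quad\text{if $v$ is black}.
\end{align*}
So at this point $g_v-g_{v'}$ is nonzero, with a sign that depends only on the color of $v$.

Apply this with $\{v,v'\}=\{v_2,v_4\}$ and $w\in\{v_1,v_3\}$. It shows that $g_{v_2}-g_{v_4}$ has one sign at $s_1,s_2$ and the opposite sign at $s_3,s_4$. In particular, the four labels are distinct. By \eqref{sep} and Rolle's theorem, $g_{v_2}-g_{v_4}$ has at most two zeros, so $\{s_1,s_2\}$ does not interlace $\{s_3,s_4\}$. In the same way, $\{s_2,s_3\}$ does not interlace $\{s_4,s_1\}$.

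Of the three ways to divide four distinct real numbers into two pairs, one is interlacing. Hence $\{s_1,s_3\}$ interlaces $\{s_2,s_4\}$. Now shift so that $s_1$ is the smallest label, and reverse if necessary so that $s_2<s_4$.
\end{proof}

\subsection{Proof of Lemma \ref{count}}\label{countSec}
We may assume $\EC\neq\emptyset$. Let $P=\sum_v\deg(v)^2$ be the number of walks $(v_1,v_2,v_3)$ of length two, and let $D$ be the number of degenerate closed walks. Given $(v_1,v_2,v_3)$, hypothesis (ii) leaves at most $\mu$ choices of $v_4$ with $s_3=s_2$. By cyclic symmetry,
\begin{equation}\label{degenerate}
D\leq4\mu P.
\end{equation}

Let $K=\lceil\log_2n\rceil$. For $0\leq k\leq K$, divide $X$ from left to right into \emph{$k$--blocks} of $2^k$ consecutive points, the last block possibly being shorter. A nondegenerate closed walk is \emph{$k$--split} if two of its labels lie in one $k$--block and the other two lie in another. We claim that for each $k$,
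\begin{equation}\label{split}
\#\{\text{$k$--split closed walks}\}\leq2D.
\end{equation}

Put $\sigma(s,s')=\sgn(s'-s)$ if $s$ and $s'$ lie in the same $k$--block, and $\sigma(s,s')=0$ otherwise. Give each closed walk the weight
\[
W=\sigma(s_1,s_2)\sigma(s_3,s_4)+\sigma(s_2,s_3)\sigma(s_4,s_1).
\]
By cyclic symmetry, the two terms have the same sum over all closed walks. Since $\sigma$ is antisymmetric,
\begin{equation}\label{squares}
\sum_{\text{closed walks}}W=-2\sum_{v_1,v_3}\Big(\sum_w\sigma\big(s(v_1w),s(wv_3)\big)\Big)^2\leq0,
\end{equation}
where $w$ runs over the common neighbors of $v_1$ and $v_3$.

The weight is unchanged by cyclic shifts and reversals. To evaluate it on a nondegenerate walk, we may therefore assume $s_1<s_2<s_3<s_4$, by Lemma \ref{cyclic}. The first term is $1$ if $s_1,s_2$ share a block and $s_3,s_4$ share a block, and is $0$ otherwise. The second term is $-1$ if all four labels share a block, and is $0$ otherwise. Hence $W=1$ on $k$--split walks, and $W=0$ on the other nondegenerate walks. On degenerate walks, $W\geq-2$. So \eqref{squares} implies \eqref{split}.

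Define the \emph{level} of a walk of length two to be the least $k$ for which its two labels share a $k$--block. Fix a level $k$ that is taken by at least $P/(K+1)$ such walks, and let $P(v,v')$ count the walks of this level from $v$ to $v'$. Then $\sum P(v,v')^2$ counts the closed walks for which $(v_1,v_2,v_3)$ and $(v_1,v_4,v_3)$ both have level $k$.

Suppose that such a closed walk is nondegenerate, so that $k\geq1$. If the $k$--block containing $s_1,s_2$ differs from the one containing $s_3,s_4$, the walk is $k$--split. If they are the same block, then each of its two $(k-1)$--blocks contains one of $s_1,s_2$ and one of $s_3,s_4$, so the walk is $(k-1)$--split. By \eqref{split} and \eqref{degenerate},
\[
\sum_{v,v'}P(v,v')^2\leq D+2D+2D\leq20\mu P.
\]

If $P(v,v')\neq0$, then $v$ and $v'$ have the same color, and their indices differ by less than $4t$. There are at most $16nt$ such ordered pairs. Cauchy--Schwarz gives
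\[
\Big(\frac{P}{K+1}\Big)^2\leq16nt\cdot20\mu P,\qquad\text{so}\qquad P\lesssim nt\mu L^2.
\]
Finally,
\[
(2\,\#\EC)^2=\Big(\sum_v\deg(v)\Big)^2\leq2nP\lesssim n^2t\mu L^2.
\]
This proves Lemma \ref{count}, and with it Lemma \ref{strips} and the estimate in Theorem \ref{main}.\qed

\appendix
\section{Dimension and the case of circles}\label{app}

\begin{proof}[Proof of the dimension statement in Theorem \ref{main}]
Let $Y$ be a cinematic BRK set. Since $U_2$ is open, each nonempty $\Gamma(x,r)$ contains an arc of the graph of $\gamma_{(x,r)}$. So there are $\lambda>0$ and a set $R$ of positive outer measure $|R|$ such that, for each $r\in R$, the set $Y$ contains a curve $\Gamma(x_r,r)$ whose projection to the $s$--axis has measure at least $\lambda$.

Consider any cover of $Y$ consisting of $n_k$ discs of radius $2^{-k}$ for each $k\geq2$. Let $Y_k$ be the union of the doubles of the discs of radius $2^{-k}$. For each $r\in R$ there is a $k$ such that the part of $\Gamma(x_r,r)$ covered by discs of radius $2^{-k}$ has projection of measure at least $\lambda k^{-2}$. Then $M_\Phi^{2^{-k}}\chi_{Y_k}(r)\geq\lambda k^{-2}$. By Chebyshev's inequality and the maximal estimate,
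\[
\lambda^3|R|\lesssim\sum_kk^{15}n_k2^{-2k}\lesssim_\epsilon\sum_kn_k2^{-k(2-\epsilon)}
\]
for every $\epsilon>0$. Hence $Y$ has Hausdorff dimension $2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{circles}]
Let $\Phi(x,y)=|x-y|$ and $a\neq b$. In the notation of Lemma \ref{graphs}, $p=-(s-x_1)/(u-x_2)$ and $p_s=-1/(u-x_2)$. Their $x$--gradients are independent, so \eqref{cinematic} holds at $(a,b)$. The compact set
\[
\{(x,y)\colon x\in[0,1]^2,\ 1/2\leq|x-y|\leq1\}
\]
is therefore covered by finitely many products $U_1\times U_2$ to which Theorem \ref{main} applies. As $|C^\delta(x,r)|\sim\delta$, this proves the bound for $M^\delta$ when the centers are restricted to $[0,1]^2$. The restricted operator depends only on the values of $f$ in $[-2,3]^2$. Translating by $\ZZ^2$ and summing the third powers removes the restriction. For the area bound, take $f$ to be the indicator function of the $\delta$--neighborhood of the BRK set, so that $M^\delta f=1$ on $[1/2,1]$.
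\end{proof}

\end{document}
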